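\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}

\newcommand{\mf}{\mathfrak}
\newcommand{\fg}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\tb}{\widetilde{\mathfrak b}{}'_\infty}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Simple vectorial Lie superalgebras: a missing series]
{Simple Lie superalgebras of polynomial vector fields: a missing series,
and a short classification for compatible gradings}
\author{Claude}
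\date{Autonomous unpublished manuscript}

\begin{abstract}
The main theorem of Leites and Shchepochkina (arXiv:2406.16760) lists the
simple complex Lie superalgebras of polynomial vector fields with a Weisfeiler
grading. It cannot be proved as stated, because the list is incomplete.
Here we (1) construct, for every even $n\geq2$, a simple Weisfeiler-graded Lie
superalgebra that is not on the list, and whose completion is not on Kac's list
of simple linearly compact Lie superalgebras; (2) prove by an elementary
argument that all exponentiable elements lie in one proper open subalgebra;
(3) deduce a short proof of the theorem for all gradings compatible with
parity. We do not prove that the enlarged list is complete for the other
gradings.
\end{abstract}

\subjclass[2020]{Primary 17B66; Secondary 17B65, 17B70}
\keywords{Lie superalgebra, Weisfeiler grading, antibracket, Cartan prolongation}

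\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{The problem. Results. Steps of the proofs}

\textbf{We work over $\C$. All W-graded and W-filtered algebras below are
infinite-dimensional.} The names of algebras are those of \cite{LSh}; for
Kac's names, see Subsection~\ref{notation}.

\subsection{Weisfeiler gradings}
A \emph{W-graded} Lie superalgebra $\fg=\bigoplus_{j\geq-d}\fg_j$ has
finite-dimensional components, and $\fg_{\geq0}$ is a maximal subalgebra.
We use the following standard properties:
\begin{itemize}
\item $\fg_{-1}$ generates $\fg_-:=\bigoplus_{j<0}\fg_j$;
\item the $\fg_0$-module $\fg_{-1}$ is irreducible;
\item (transitivity) no non-zero element of degree $\geq0$ commutes with
$\fg_{-1}$.
\end{itemize}
For $d=1$, these properties imply that the grading is a W-grading.
The grading is \emph{compatible} if $\fg_j$ has parity $j\bmod 2$.
We denote by $D$ the derivation that acts on $\fg_j$ as multiplication by $j$.

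By a \emph{simple complete algebra} we mean an infinite-dimensional Lie
superalgebra $\cL$ that is complete with respect to a filtration
$\cL=\cL_{-d}\supset\dots\supset\cL_0\supset\cL_1\supset\cdots$ with
finite-dimensional quotients and $\cL_0\neq\cL$, and has no non-trivial closed
ideals. The completion $\prod\fg_j$ of a simple W-graded algebra is one, since
the lowest components of the elements of an ideal span an ideal of $\fg$.
Let $\cL^*$ be the continuous dual of $\cL$. An even element is
\emph{exponentiable} if it acts locally finitely on $\cL^*$. Let $\cE$ be the
set of exponentiable elements.

\subsection{The statement in question}\label{list}
The main theorem of \cite{LSh} asserts that every simple W-graded Lie
superalgebra is one of the tabulated regradings of a member of the 14 series
\[
\mf{vect},\ \mf{svect},\ \mf{svect}',\ \mf k,\ \mf h,\ \mf h_\lambda(2|2),\
\mf m,\ \mf{sm},\ \mf b_\lambda,\ \mf b'_1,\ \mf b'_\infty,\ \mf{le},\
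\mf{sle}',\ \widetilde{\mf{sb}}_\mu
\]
or of one of the 5 exceptional algebras $\mf{vas}$, $\mf{kas}$, $\mf{vle}$,
$\mf{mb}$, $\mf{kle}$. The problem we set out to solve was to find a simpler
proof of this theorem. \textbf{At full strength there is no such proof: the
theorem is false.}

\begin{Theorem}[The list is incomplete]\label{thA}
The Lie superalgebra $\mf p(J)$ of Subsection~$\ref{plane}$ and the Lie
superalgebras $\tb(n;n)$ of Subsection~$\ref{series}$, where $n\geq2$ is even,
are simple and W-graded of depth $1$. None of their completions is isomorphic,
as a topological algebra, to the completion of an algebra named in
Subsection~$\ref{list}$, or to an algebra on Kac's list
\cite[Theorem~1]{K5}. The algebras $\tb(n;n)$ have pairwise non-isomorphic
completions.
\end{Theorem}

Since this contradicts a long-accepted classification, we treat the small
example $\mf p(J)$ separately. It can be checked by hand in a few lines, and it
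is enough to refute the theorem.

The next two results simplify parts of the classification that are true.
Their statements are essentially known, see \S\ref{history}.

\begin{Theorem}[Exponentiable elements]\label{thB}
Let $\cL$ be a simple complete algebra.

\emph{1)} The set $\cE$ is a proper open subalgebra of $\cL_\ev$, and $\cL^*$
is a locally finite $\cE$-module.

\emph{2)} The even part of every proper open subalgebra of $\cL$ lies in
$\cE$, and $\cE$ is the even part of some maximal open subalgebra.

\emph{3)} If $X\in\cL_\ev\setminus\cE$, then $[X,\cL]=\cL$.
\end{Theorem}

\begin{Theorem}[Compatible gradings]\label{thC}
A simple Lie superalgebra with a compatible W-grading is isomorphic, as a
graded algebra, to exactly one of
\[
\mf k(1|n)\ \ (n\neq0,2),\qquad \mf{kas},\qquad \mf{vle}(3|6),\qquad
\mf{mb}(3|8),\qquad \mf{kle}(5|10).
\]
\end{Theorem}

\subsection{What is not proved}
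Theorem~\ref{thC} is the classification of \cite{LSh} for compatible gradings,
with no assumption on the depth. For incompatible gradings we prove no
classification.

\textbf{Open problem.} Is the list of \cite{LSh} complete after the algebras
of Theorem~\ref{thA} are added to it?

\subsection{The steps}
\textbf{Step 1} derives Theorem~\ref{thB} from the
Poincar\'e--Birkhoff--Witt (PBW) theorem.
\textbf{Step 2} separates the new algebras from the known ones by means of
Jordan decomposition.
\textbf{Step 3} shows that, in a compatible grading, $\fg_{-2}\neq0$ and
$\fg_{-2}\cap\cE=0$.
\textbf{Step 4} settles the case $\dim\fg_{-2}=1$ by means of a Clifford
algebra.
\textbf{Step 5} settles the case $\dim\fg_{-2}>1$ by means of one Jacobi
identity.

\section{Background and the new examples}

\subsection{The facts we quote}\label{facts}
Apart from textbook representation theory and the standard descriptions of the
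known algebras, we use the following. Facts (F1)--(F3) are needed only for
Theorem~\ref{thC}.

(F1) Let $\mf a\subset\mf{gl}(W)$ be an irreducible Lie algebra, where
$\dim W\geq2$. If $\mf a$ contains an operator of rank 1, or if $\mf aw=W$ for
every $w\neq0$, then $[\mf a,\mf a]$ is $\mf{sl}(W)$ or $\mf{sp}(W)$. See
\cite{GQS, Gu} and \cite[\S3]{K5}.

(F2) The algebra $\mf k(1|n)$ is the Cartan prolong of its non-positive part.
The algebra $\mf{kas}$ is a proper, simple, infinite-dimensional graded
subalgebra of $\mf k(1|6)$ with the same non-positive part. See
\cite{Sh, CK2}.

(F3) Each algebra $\mf e$ of the following table is the Cartan prolong of its
non-positive part, and $\mf e_1$ generates $\mf e_{>0}$. Here $W=\mf e_{-2}$,
and the entries are modules over $[\mf e_0,\mf e_0]$. See \cite{Sh, CK2, KR}.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c|c|c|}
\hline
\mf e&\mf e_{-3}&\mf e_{-1}&\mf e_0&\mf e_1\\ \hline
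\mf{vle}(3|6)&0&W^*\otimes\C^2&\mf{gl}(3)\oplus\mf{sl}(2)&
 (S^2W^*\oplus\Lambda^2W^*)\otimes\C^2\\
\mf{mb}(3|8)&\C^2&W^*\otimes\C^2&\mf{gl}(3)\oplus\mf{sl}(2)&
 (S^2W^*\oplus\Lambda^2W^*)\otimes\C^2\\
\mf{kle}(5|10)&0&\Lambda^2W^*&\mf{sl}(5)&\text{irreducible}\\ \hline
\end{array}
\]
A transitive graded algebra embeds in the Cartan prolong of its non-positive
part. Facts (F2) and (F3) only describe the algebras in the answer. No
classification of Lie superalgebras is used.

\subsection{An example on the plane}\label{plane}
Let $\epsilon(a,b)=\det(a,b)$ for $a,b\in\C^2$. Fix a $2\times2$ matrix $A$
with $\tr A=-1$, so that
\begin{equation}\label{trA}
\epsilon(Aa,b)+\epsilon(a,Ab)=-\epsilon(a,b).
\end{equation}
Set $\mf p(A)_\ev=\mf{der}\,\C[x,y]$ and $\mf p(A)_\od=\C[x,y]\otimes\C^2$.
For $X$ even and $s,t$ odd, define the function $[X,s]$ and the vector field
$[s,t]$ by
\[
[X,s]=X(s)+(\Div X)As,\qquad
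\iota_{[s,t]}(dx\wedge dy)=\theta(s,t):=\epsilon(ds,At)+\epsilon(dt,As).
\]
If $A$ is diagonal, the odd part is a sum of two modules of densities, as in
the known description of $\mf b_\lambda(2)$. The new case is the Jordan block
\[
J=\begin{pmatrix}-1/2&1\\0&-1/2\end{pmatrix}.
\]

\begin{Proposition}[On $\mf p(A)$]\label{prPlane}
The space $\mf p(A)$ is a Lie superalgebra. If $A$ is invertible, it is simple
and W-graded of depth $1$. For $A=J$, the derivation $D$ is the semisimple part
of $\ad X$ for an even $X$ of degree $0$, and $D$ is an outer derivation of the
completion.
\end{Proposition}

\begin{proof}
The odd part is a module over the even part, because $\Div$ is a cocycle.
For any function $\varphi$, we have
$\theta(\varphi As,t)+\theta(s,\varphi At)=-\varphi\,\theta(s,t)$: the terms
with $d\varphi$ cancel, and \eqref{trA} applies to the rest. Taking
$\varphi=\Div X$, we get
\[
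\theta([X,s],t)+\theta(s,[X,t])=(L_X-\Div X)\,\theta(s,t)
=\iota_{[X,[s,t]]}(dx\wedge dy).
\]
This is the Jacobi identity with two odd arguments.

It remains to check that $[Y,s]=0$ for
\[
Y=\tfrac12[s,s]=\epsilon(s_y,As)\,\partial_x-\epsilon(s_x,As)\,\partial_y .
\]
Any three vectors of $\C^2$ satisfy
$\epsilon(b,c)a-\epsilon(a,c)b=-\epsilon(a,b)c$. Hence
$Y(s)=-\epsilon(s_x,s_y)As$. By \eqref{trA},
\[
\Div Y=\epsilon(s_y,As_x)-\epsilon(s_x,As_y)=\epsilon(s_x,s_y).
\]
So $[Y,s]=Y(s)+(\Div Y)As=0$.

Give degree $j$ to the elements, even or odd, whose coefficients are
homogeneous of degree $j+1$. The centralizer of $\partial_x$ and $\partial_y$
is the component of degree $-1$, so the grading is transitive. For
$a,b\in\C^2$, we have $[\partial_x,xa]=a$ and
$[xa,b]=-\epsilon(a,Ab)\partial_y$. So this component is irreducible if $A$ is
invertible. By differentiating, we see that a non-zero ideal meets this
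component. The ideal therefore contains $\partial_x$, and hence
$[\partial_x,\mf p(A)]=\mf p(A)$.

The Euler field $X=x\partial_x+y\partial_y$ acts as $D$ on the even part and as
$D+(1+2A)$ on the odd part. The matrix $1+2J$ is nilpotent and non-zero. So,
for $A=J$, the semisimple part of $\ad X$ is $D$, and $\ad X\neq D$. But $X$ is
the only formal vector field that acts as $D$ on the even part. Hence $D$ is
outer.
\end{proof}

\subsection{The series $\tb(n;n)$}\label{series}
Let $n\geq2$ be even. Let
\[
\cB=\C[z^{\pm1},q_1,\dots,q_n,\tau,\xi_1,\dots,\xi_n],
\]
where $z,q_i$ are even and $\tau,\xi_i$ are odd. The antibracket
\[
\{F,G\}=F_zG_\tau+(-1)^{p(F)}F_\tau G_z
+\sum_i\big(F_{q_i}G_{\xi_i}+(-1)^{p(F)}F_{\xi_i}G_{q_i}\big)
\]
makes $\cB$, with parity reversed, a Lie superalgebra. The operator
$\Delta=\partial_z\partial_\tau+\sum\partial_{q_i}\partial_{\xi_i}$ satisfies
$\Delta^2=0$ and
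\begin{equation}\label{BV}
\Delta(FG)=\Delta(F)G+(-1)^{p(F)}F\Delta(G)+(-1)^{p(F)}\{F,G\}.
\end{equation}
Set
\[
\Xi=\xi_1\cdots\xi_n,\qquad \mu=1+\Xi,\qquad \sigma=\mu/z,\qquad
\Delta_\sigma=\sigma^{-1}\circ\Delta\circ\sigma .
\]
The function $\sigma$ is even and $\Delta\sigma=0$. So
$\Delta_\sigma-\Delta=\sigma^{-1}\{\sigma,\cdot\}$ is a derivation of the
product. Hence $\Delta_\sigma$ also satisfies \eqref{BV}, and
$\Delta_\sigma^2=0$. Therefore,
\begin{equation}\label{exact}
\{F,G\}=(-1)^{p(F)}\Delta_\sigma(FG)\quad\text{for }F,G\in\Delta_\sigma(\cB).
\end{equation}

Let $\cB^w_k$ consist of the elements of total degree $w$ in $z,q$ and of total
degree $k$ in $\tau,q$. The operator $\Delta_\sigma$ lowers both degrees by 1.
By \eqref{exact},
\[
\tb(n;n):=\bigoplus_{j\geq-1}\fg_j,\quad\text{where }
\fg_j:=\Delta_\sigma(\cB^2_{j+2})\subset\cB^1_{j+1},
\]
is a graded Lie superalgebra. The name reflects the fact, not used below, that
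the same formulas with $\mu=1$ give $\mf b'_\infty(n;n)$.

Let us compute the components. Let $P_k\subset\C[q,\xi]$ be the space of
elements of degree $k$ in $q$, and let $\Lambda=P_0$. Set
$\delta=\mu^{-1}\circ\sum\partial_{q_i}\partial_{\xi_i}\circ\mu$, so that
$\delta^2=0$. The space $\cB^2_{j+2}$ consists of the elements
$z^{-j}f+z^{1-j}\tau g$ with $f\in P_{j+2}$ and $g\in P_{j+1}$, and
\[
\Delta_\sigma(z^{-j}f+z^{1-j}\tau g)=z^{-j}(\delta f-jg)-z^{1-j}\tau\,\delta g .
\]
Hence
\begin{align*}
\fg_j&=\{F_j(h):=z^{-j}h+\tfrac1j z^{1-j}\tau\,\delta h\mid h\in P_{j+1}\}
\quad\text{for }j\neq0,\\
\fg_0&=\delta P_2\oplus z\tau\,\delta P_1 .
\end{align*}
In particular, $\fg_{-1}=z\Lambda$. The space $\delta P_1$ consists of the
$\varphi\in\Lambda$ such that $\Xi$ does not occur in $\mu\varphi$. It contains
$\mu^{-1}$ and all the $\xi_i$. \textbf{It does not contain $1$.}

\begin{Proposition}[On $\tb(n;n)$]\label{prSeries}
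The algebra $\fg=\tb(n;n)$ is simple and W-graded of depth $1$. The derivation
$D$ is the semisimple part of $\ad X$ for an even $X\in\fg_0$, and $D$ is an
outer derivation of the completion.
\end{Proposition}

\begin{proof}
\emph{Transitivity.} We have $\{z,F\}=F_\tau$ and
$\{z\xi_i,F\}=\xi_iF_\tau-zF_{q_i}$. So an element of $\cB$ that commutes with
$\fg_{-1}$ does not depend on $\tau$ and $q$.

\emph{Irreducibility.} Identify $\fg_{-1}$ with $\Lambda$. The element
$z\tau\xi_i\in\fg_0$ acts as multiplication by $\xi_i$. The element
$\mu^{-1}q_i=\delta(\frac12\mu^{-1}q_i^2\xi_i)\in\fg_0$ acts as
$\mu^{-1}\partial_{\xi_i}$. These operators generate the associative algebra
$\operatorname{End}\Lambda$.

\emph{Simplicity.} By the above, every non-zero ideal contains $\fg_{-1}$. So
it suffices to show that $[\fg_{-1},\fg_{j+1}]=\fg_j$ for $j\geq0$. By
\eqref{exact}, this holds if the products of elements of $\fg_{-1}$ and
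$\fg_{j+1}$ span $\cB^2_{j+2}$. Let $h\in P_{j+2}$. Since
$\delta(\xi_ih)=h_{q_i}-\xi_i\,\delta h$, we have
\[
z\cdot F_{j+1}(\xi_ih)-z\xi_i\cdot F_{j+1}(h)
=\tfrac1{j+1}\,z^{1-j}\tau\,h_{q_i}.
\]
These elements span $z^{1-j}\tau P_{j+1}$. Together with the products
$z\cdot F_{j+1}(h)$, they span $\cB^2_{j+2}$.

\emph{The derivation $D$.} The operator
$\{z\tau,\cdot\}=\tau\partial_\tau-z\partial_z$ acts on $\fg$ as $D$. Take
\[
X=z\tau\mu^{-1}=z\tau-z\tau\,\Xi\in\fg_0 .
\]
The operator $\{z\tau\,\Xi,\cdot\}$ commutes with $D$. It is nilpotent, because
it raises the degree in $\xi$ by at least $n-1$. So the semisimple part of
$\ad X$ is $D$.

Suppose that $D=\ad Y$ with $Y$ in the completion, and let $Y_0$ be the
component of $Y$ of degree 0. Then $Y_0-z\tau\in\cB^1_1$ commutes with
$\fg_{-1}$, so $Y_0=z\tau$. But $z\tau\notin\fg_0$, since $1\notin\delta P_1$.
\end{proof}

\section{Step 1. Exponentiable elements}

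\begin{Lemma}[Open subalgebras and stabilizers]\label{lOpen}
Let $\cL$ be a simple complete algebra.

\emph{a)} The module $\cL^*$ is locally finite over every proper open
subalgebra $\cP$.

\emph{b)} The stabilizer of a non-zero finite-dimensional subsuperspace
$F\subset\cL^*$ is a proper open subalgebra.
\end{Lemma}

\begin{proof}
a) Set $\cP_0=\cP$ and $\cP_{k+1}=\{a\in\cP_k\mid[a,\cL]\subset\cP_k\}$. By
induction, each $\cP_k$ is $\cP$-stable. Each is also open, since the condition
on $a$ needs to be tested only on a finite-dimensional complement to $\cP$.
The intersection of the $\cP_k$ is a proper closed ideal, hence zero. So
$\cL^*$ is the union of their annihilators, which are finite-dimensional
$\cP$-modules.

b) The space $F$ vanishes on some $\cL_k$, so its stabilizer contains
$\cL_{k+d}$. If the stabilizer were $\cL$, the annihilator of $F$ would be a
non-trivial closed ideal.
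\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thB}$]
By a), the set $\cE$ contains the even part of every proper open subalgebra,
in particular $(\cL_0)_\ev$. So the linear span $\mathcal S$ of $\cE$ is open
in $\cL_\ev$. For $X\in\cE$, the maps $\exp(t\ad X)$ are well-defined
continuous automorphisms of $\cL$. They preserve $\cE$, and hence
$\mathcal S$. Differentiating in $t$, we see that $\mathcal S$ is a subalgebra.

Choose a basis $X_1,\dots,X_r\in\cE$ of $\mathcal S$ modulo $(\cL_0)_\ev$. By
the PBW theorem, for any $\lambda\in\cL^*$,
\[
U(\mathcal S)\lambda=\C[X_1]\cdots\C[X_r]\,U\big((\cL_0)_\ev\big)\lambda .
\]
Each factor sends finite-dimensional spaces to finite-dimensional ones. So
$\cL^*$ is locally finite over $\mathcal S$, and $\mathcal S=\cE$.

Suppose that $\cE=\cL_\ev$. Let $Y_1,\dots,Y_s$ be a basis of $\cL_\od$ modulo
$(\cL_0)_\od$. Then
\[
U(\cL)\lambda=(\C+\C Y_1)\cdots(\C+\C Y_s)\,\C[X_1]\cdots\C[X_r]\,
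U(\cL_0)\lambda
\]
is finite-dimensional, contrary to b). This proves 1).

By 1), the algebra $\cE$ preserves a non-zero finite-dimensional subsuperspace
of $\cL^*$. By b), it lies in a proper open subalgebra, and hence in a maximal
one. This proves 2).

If an even $X$ kills a non-zero vector of $\cL^*$, it kills one that is
homogeneous in parity. Then $X\in\cE$ by b) and a). So every even
$X\notin\cE$ is injective on $\cL^*$, and therefore surjective on $\cL$.
\end{proof}

If $\cL=\prod\fg_j$, then $\cE$ is graded, being stable under the automorphisms
$\exp(tD)$.

\section{Step 2. The new examples are not on the lists}

Call a simple complete algebra $\cL$ \emph{splittable} if, for every
$X\in\cE$, the semisimple part of the action of $X$ on $\cL^*$ is the action of
an element of $\cL$. This property and the number $\dim\cL_\ev/\cE$ are
invariants of the topological algebra $\cL$. By Propositions~\ref{prPlane}
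and~\ref{prSeries}, \textbf{the completions of the new algebras are not
splittable.}

\begin{Lemma}[A criterion]\label{lSplit}
Suppose that

\emph{(i)} $(\cL_0)_\ev$ is a maximal subalgebra of $\cL_\ev$.

\noindent Then $\cE=(\cL_0)_\ev$. Suppose also that

\emph{(ii)} $(\cL_0)_\ev=\mf r\oplus(\cL_1)_\ev$, where $\mf r$ is a reductive
subalgebra whose center acts semisimply on $\cL^*$.

\noindent Then $\cL$ is splittable.
\end{Lemma}

\begin{proof}
The first claim follows from Theorem~\ref{thB}. Write $X\in\cE$ as
$s+\nu+X_+$, where $X_+\in\cL_1$ and $s+\nu$ is a Jordan decomposition in
$\mf r$, with $\nu\in[\mf r,\mf r]$ nilpotent.

Suppose that $[s,X_+]\in\cL_k$ for some $k\geq1$. Write $X_+=X'+X''$, where
$[s,X']=0$ and $X''\in[s,\cL_k]$. The operator $\ad(s+\nu)$ is invertible on
the image of $\ad s$ in $\cL_k/\cL_{k+1}$. So there is an even $Y\in\cL_k$ such
that
\[
\exp(\ad Y)X\equiv X-X''\pmod{\cL_{k+1}}.
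\]
Do this for $k=1,2,\dots$. The product of the automorphisms converges, so we
may assume that $[s,X_+]=0$. Then $\nu+X_+$ commutes with $s$ and is locally
nilpotent on $\cL^*$. Hence the semisimple part of $X$ is $s$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thA}$]
The regradings of one algebra tabulated in \cite{LSh} commute with each other
and have finite-dimensional components, so they define the same completion.
We may therefore take the standard gradings of the series and of $\mf{vas}$,
and the compatible gradings of the other four exceptional algebras. Recall that
$\mf h_\lambda(2|2)$ is a regrading of $\mf b_\lambda(2)$. Set
$\mf r=(\fg_0)_\ev$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|l|l|l|}
\hline
\fg&\mf r&(\fg_-)_\ev\\ \hline
\mf{vect}(m|n),\ \mf{svect}(m|n),\ \mf{svect}'(1|n)&
 \mf{gl}(m|n)_\ev\text{ or }\mf{sl}(m|n)_\ev&\C^m\\
\mf h(2m|n)&\mf{sp}(2m)\oplus\mf o(n)&\C^{2m}\\
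\mf k(2m+1|n)&\mf{sp}(2m)\oplus\mf o(n)\oplus\C D&\C^{2m}\oplus\C\\
\mf m,\ \mf{sm},\ \mf b_\lambda,\ \mf b'_1,\ \mf b'_\infty,\ \mf{le},\ \mf{sle}'&
 \mf{sl}(n)\subset\mf r\subset\mf{gl}(n)\oplus\C D&\C^n\\
\mf{vas}&\mf{gl}(4)&\C^4\\
\mf{kas}&\mf o(6)\oplus\C D&\C\\
\mf{vle}(3|6),\ \mf{mb}(3|8)&\mf{gl}(3)\oplus\mf{sl}(2)&\C^3\\
\mf{kle}(5|10)&\mf{sl}(5)&\C^5\\ \hline
\end{array}
\]
In every line, the center of $\mf r$ consists of diagonalizable linear vector
fields, so (ii) holds.

Except for $\mf k(2m+1|n)$ with $m>0$, the $\mf r$-module $(\fg_-)_\ev$ is
irreducible, so (i) holds. In the remaining case, a subalgebra strictly
containing $(\cL_0)_\ev$ contains one of the two summands. It then contains
both, because $[\C^{2m},\C^{2m}]=\fg_{-2}$ and
$[\fg_{-2},(\fg_1)_\ev]=\C^{2m}$. So the completions of all these algebras are
splittable.

The entries of \cite{LSh} with an odd parameter are not simple algebras over
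$\C$. Two series of filtered deformations remain, see \cite{CK1, K5}.

The first is $SHO^\sim(n,n)$ for $n$ even, the completion of
$\widetilde{\mf{sb}}_\mu$. It is a filtered deformation of $\mf{sle}(n)$. So
$(\cL_0/\cL_1)_\ev=\mf{sl}(n)$ acts irreducibly on $(\cL/\cL_0)_\ev$, which
gives (i). This $\mf{sl}(n)$ lifts to $\cL_0$ by Levi's theorem, which gives
(ii). Hence $SHO^\sim(n,n)$ is splittable.

The second is $SKO^\sim(n,n+1)$ for $n$ odd, a filtered deformation of some
$\mf b_\lambda(n)$. Condition (i) holds for the same reason, so
$\dim\cL_\ev/\cE=n$ is odd.

It remains to compute this number for the new algebras. For $\mf p(J)$ it is 2,
by (i). For $\tb(n;n)$, the even part of $\fg_{-1}$ is
$z\Lambda^1\oplus z\Lambda^3\oplus\cdots$. If $h\in\Lambda^{\geq3}$ is odd,
then $z\notin[zh,\fg_0]$, so $zh\in\cE$ by Theorem~\ref{thB}. The elements
$q_i\xi_j=\delta(\frac12q_i^2\xi_i\xi_j)$, where $i\neq j$, lie in $\fg_0$ and
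act irreducibly on $z\Lambda^1$. Since $\cE\neq\cL_\ev$, we get
$\dim\cL_\ev/\cE=n$. This number is even, and it distinguishes the algebras
$\tb(n;n)$ from each other.
\end{proof}

\section{Step 3. Compatible gradings: reduction to degree $-2$}

In Steps 3--5, $\fg$ is simple with a compatible W-grading, and $\cE$ refers to
its completion. Set $V=\fg_{-1}$ and $n=\dim V$. In $S^iV$ and $\Lambda^iV$, we
regard $V$ as an ordinary vector space. Duals of graded spaces are graded duals.

The Lie algebra $\fg_0\subset\mf{gl}(V)$ is irreducible. So it is reductive
with center inside $\C D$, and every $\fg_j$ is a completely reducible
$\fg_0$-module.

\subsection{The first non-exponentiable component}
By Theorem~\ref{thB}, there is a least $k\geq1$ such that
$W:=\fg_{-2k}\not\subset\cE$. Let $W'$ be a $\fg_0$-stable complement to
$W\cap\cE$. For a non-zero $X\in W'$, the same theorem gives
$W=[X,\fg_0]\subset W'$. Hence $W\cap\cE=0$, and
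\begin{equation}\label{onto}
[X,\fg_j]=\fg_{j-2k}\quad\text{for all $j$ and all non-zero }X\in W.
\end{equation}

Set $m=\dim W$. If $m>1$, then (F1) gives $[\fg_0,\fg_0]=\mf s\oplus\mf a$,
where $\mf s$ is $\mf{sl}(W)$ or $\mf{sp}(W)$ and $[\mf a,W]=0$. Suppose that
$m$ is even. The central element $-1$ of $SL(W)$ or $Sp(W)$ acts on $V$ as
$\pm1$. So it acts trivially on the quotient $W$ of $V^{\otimes2k}$, which is
absurd. Thus, \textbf{$m$ is odd, and $\mf s=\mf{sl}(W)$ if $m>1$.}

The module $\fg_{-4k}=[X,W]$ is a quotient of $\Lambda^2W$ of dimension less
than $m$. Hence it is zero, and $\fg_j=0$ for all $j\leq-4k$.

\begin{Lemma}[An element of rank 1]\label{lRank}
There exist $y\in\fg_{2k-1}$ and non-zero $f\in W^*$ and $\psi\in V$ such that
\[
[y,\fg_{1-4k}]=0\quad\text{and}\quad[X,y]=f(X)\psi\ \text{ for all }X\in W.
\]
\end{Lemma}

\begin{proof}
The space $\mf z=\fg_{1-4k}$ is odd and central in $\fg_-$. Its centralizer
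$\mf c$ in $\fg$ is a graded subalgebra containing $\fg_-$, and
$\mf c^*=\fg^*/\mf z\fg^*$. Since $W$ is commutative, we can consider the
graded $S(W)$-module $M=S(W)V^*\subset\mf c^*$.

Suppose that $\dim M<\infty$, and fix a non-zero $X\in W$. The vectors of
$\mf c^*$ killed by a power of $X$ form a $\fg_-$-submodule, because $\ad X$ is
nilpotent on $\fg_-$. This submodule contains $V^*$. By transitivity, it
contains $\mf c_j^*$ for all $j\geq-1$. Since $X$ maps $\mf c_j^*$ to
$\mf c_{j+2k}^*$, it is all of $\mf c^*$. So $X$ is locally nilpotent on each
of the finitely many non-zero quotients $\mf z^i\fg^*/\mf z^{i+1}\fg^*$, and
hence on $\fg^*$. This contradicts $X\notin\cE$.

Thus $M$ is finitely generated and infinite-dimensional. By the
Nullstellensatz, its fiber at some point $f\neq0$ of $W^*$ is non-zero. So
there is a non-zero functional $\ell$ on $M$ with
$\ell(X\lambda)=f(X)\ell(\lambda)$. Its restriction to $V^*$ is a vector
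$\psi$, and $\psi\neq0$ because $V^*$ generates $M$. Its restriction to
$WV^*\subset\mf c^*_{2k-1}$ is given by an element of $\mf c_{2k-1}$. Up to
sign, this element is the required $y$.
\end{proof}

For $u\in\fg_{1-2k}$, set $T_u=-[u,y]\in\fg_0$. The Jacobi identity gives
\begin{align}
T_uX&=f(X)[u,\psi]&&\text{for }X\in W,\label{TW}\\
T_uv+[u,[v,y]]&=f([u,v])\psi&&\text{for }v\in V.\label{TV}
\end{align}

\begin{Lemma}[Main reduction]
We have $k=1$.
\end{Lemma}

\begin{proof}
Suppose that $k>1$.

1) \emph{We have $[\fg_j,\fg_{-j-1}]=0$ for even $j$ with $0<j<2k$.}

The graded Lie algebra $\mf q=(\cE\cap\fg)+\C D$ acts locally finitely on
$\fg^*$. Let $Q$ be an irreducible quotient of the $\mf q$-module generated by
$V^*$. Then $V^*$ is a graded component of $Q$. The image of $\mf q$ in
$\mf{gl}(Q)$ is reductive with scalar center. So $D$ acts on $Q$ as $h$ plus a
scalar, where $h\in[\mf q,\mf q]$. We may take $h$ of degree 0, so that
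$h\in\fg_0$.

This $h$ is a scalar on $V$, hence a multiple of $D$. On
$\fg_\ev/(\cE\cap\fg)$, the trace of $h$ is zero, while the trace of $D$ is
negative. So $h=0$, and $Q=V^*$ lies in a single degree. Since
$\fg_{\pm j}\subset\mf q$, the products of elements of $\fg_j$ and $\fg_{-j}$
kill $V^*$, and hence $V$. As $\fg_{-j-1}=[\fg_{-j},V]$, the claim follows.

2) \emph{We have $[\fg_{-i},\fg_{i-2k}]=0$ for $2\leq i\leq2k-2$.}

For $i$ even, this space lies in $\cE\cap W=0$. For $i$ odd, it commutes with
$\fg_{2k-1}$ by 1) and the Jacobi identity, so it vanishes by \eqref{onto}.

Thus the ideal $[\fg_{\leq-2},\fg_{\leq-2}]$ of $\fg_-$ has no component of
degree $-2k$. So the bracket $[v_1,[v_2,\dots,[v_{2k-1},v_{2k}]\dots]]$ is
skew-symmetric in its first $r:=2k-2$ arguments. Hence $W$ is a quotient of
$\Lambda^rV\otimes S^2V$, and $n\geq r\geq2$.

3) \emph{We have $[\fg_0,\fg_0]=\mf{sl}(V)$, $W\simeq V$, and $n\geq3$.}

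By 1), equation \eqref{TV} reads $T_uv=f([u,v])\psi$. So some $T_u$ has rank 1
on $V$. By (F1), $[\fg_0,\fg_0]$ is $\mf{sl}(V)$ or $\mf{sp}(V)$. If $m>1$, it
is also $\mf{sl}(W)$ with $m$ odd, so it is $\mf{sl}(V)$ and $m=n$. If $m=1$,
the functionals $f([u,\cdot])$ form a non-zero submodule of $V^*$. Then
$\fg_0\supset\psi\otimes V^*$, and again we get $\mf{sl}(V)$.

The summands of $\Lambda^rV\otimes S^2V$ correspond to the partitions
$(3,1^{r-1})$ and $(2,1^r)$. Only the second can have dimension 1 or $n$, and
only if $n=r+1$, in which case it is isomorphic to $V$.

4) \emph{The contradiction.}

Identify $W$ with $V$ as $\mf{sl}(V)$-modules. The two actions of $T_u$ differ
by a scalar and have rank at most 1. Since $n\geq3$, they coincide:
\[
f([u,v])\psi=f(v)[u,\psi].
\]
So all the operators $v\mapsto[u,v]$ preserve $\ker f$. They form an
$SL(V)$-stable space, so they preserve every hyperplane. Hence $[u,v]=c(u)v$
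for a functional $c$. For $b\in\fg_{2-2k}$, part 2) gives
\[
0=[[v,v],b]=2[v,[v,b]]=2c([v,b])\,v .
\]
So $c=0$ on $[V,\fg_{2-2k}]=\fg_{1-2k}$. Then $W=0$, which is false.
\end{proof}

From now on, $W=\fg_{-2}$ and $\fg_{-4}=0$.

\section{Step 4. The case where $\dim\fg_{-2}=1$}

Let $W=\C\zeta$ and $[v,v']=(v,v')\zeta$. The form $(\cdot,\cdot)$ is
symmetric, and it is non-degenerate because $V$ is irreducible. The identity
$[v,[v,v]]=0$ gives $\fg_{-3}=0$. So $\fg\subset\mf k:=\mf k(1|n)$.
By \eqref{onto}, $\fg_0$ acts non-trivially on $W$. Hence
$\fg_0=\mf a\oplus\C D$, where $\mf a\subset\mf o(V)$ is semisimple and
irreducible. In particular, $n\neq2$.

\subsection{A right ideal in the Clifford algebra}
Let $U=U(\fg_-)=\bigoplus U_i$, where $U_i$ lowers degrees by $i$. The action
gives a pairing $U_i\times\mf k_{i-2}\to\C\zeta$. It is perfect: it has no
kernel on the right by transitivity, and the dimensions agree by the PBW
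theorem.

Let $I\subset U$ be the annihilator of $\fg$. It is a proper, graded,
$\mf a$-stable right ideal, and it determines $\fg$. Since
$[\zeta,\fg]=\fg$, the $\C[\zeta]$-module $U/I=\fg^*$ is torsion-free, hence
free.

Let $N$ be the image of $I$ in the Clifford algebra $C=U/(\zeta-1)$. It is a
right ideal, graded by parity. Two homogeneous elements of $U$ of the same
parity have the same image in $C$ only if they differ by a factor that is a
power of $\zeta$. As $U/I$ is torsion-free, $I_i$ consists of all elements of
$U_i$ whose image lies in $N$. So $N$ determines $\fg$, and $N\neq C$.

\subsection{We have $\mf a=\mf o(V)$}
Embed $\Lambda^iV$ in $U_i$ and in $C$ by antisymmetrization. Then
$U_2=\Lambda^2V\oplus\C\zeta$. For $a\in\mf o(V)$,
\[
(vv'-v'v)\cdot a=-2(v,av')\zeta,\qquad (vv'-v'v)\cdot D=0,\qquad
\zeta\cdot D\neq0 .
\]
So, if $\Lambda^2V$ is identified with $\mf o(V)$, then $I_2=\mf a^\perp$, the
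orthogonal complement for the trace form.

Since $\mf o(V)=\mf a\oplus\mf a^\perp$, the space
$\mf j=\mf a^\perp+[\mf a^\perp,\mf a^\perp]$ is an ideal of $\mf o(V)$. It
lies in $N$. Suppose that $\mf j\neq0$. We have $\mf j\neq\mf o(V)$, because
$\Lambda^2V$ contains invertible elements of $C$. So $n=4$ and
$\mf j\simeq\mf{sl}(2)$. Now $\mf a$ is a proper semisimple subalgebra of
$\mf o(4)$ containing $\mf j^\perp$, so $\mf a=\mf j^\perp$. But $\mf j^\perp$
is reducible on $V$. Hence $\mf j=0$, that is, $\mf a=\mf o(V)$ and $I_2=0$.

\subsection{The possible ideals}
The space $N$ is stable under right multiplication and under commutators with
$\Lambda^2V$, which generates $C_\ev$. So $N_\ev$ is a two-sided ideal of
$C_\ev$. Also $N=N_\ev C$, since $V$ contains invertible elements. If $N=0$,
then $\fg=\mf k(1|n)$.

Otherwise $C_\ev$ is not simple. So $n=2l$ and $N=(1+\Gamma)C$, where $\Gamma$
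is one of the two elements of $\Lambda^nV$ with square 1. The ideal $N$
consists of the $u$ with $\Gamma u=u$, and $\Gamma\Lambda^iV=\Lambda^{n-i}V$.
Hence $I_i=0$ for $i<l$, and $I_l\neq0$. As $I_2=0$ and $n\neq2$, we get
$l\geq3$.

Suppose that $l\geq4$. Then $\fg_1=\mf k_1$. So the centralizer of $\zeta$ in
$\fg$ contains the contact fields whose generating functions are the monomials
of degree at most 3 in the odd indeterminates $\theta_i$. We have
\[
\{\theta_a\theta_b\theta_c,\ \theta_c\theta_S\}=\pm\theta_a\theta_b\theta_S
\quad\text{for distinct }a,b,c\notin S.
\]
So the same holds for all monomials of degree less than $n$, and the
centralizer has dimension at least $2^n-1$. But its dual is $U/(I+\zeta U)$.
Since $U/I$ is free over $\C[\zeta]$, this dual has dimension
$\dim C/N=2^{n-1}$. This is a contradiction.

Thus $n=6$. A reflection of $V$ interchanges the two choices of $\Gamma$, so
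$\fg$ is unique up to isomorphism. By (F2), it is $\mf{kas}$.

\section{Step 5. The case where $\dim\fg_{-2}>1$}

Let $m=2l+1\geq3$. Write $V=V'\otimes V''$, where $V'$ is an irreducible
$\mf{sl}(W)$-module and $V''$ is a faithful irreducible $\mf a$-module. Extend
the action on $V'$ to a representation $\rho$ of $\mf{gl}(W)$ by setting
$\rho(1)=\frac12$. Then $\fg_0\subset\mf{gl}(W)\oplus\mf a$. For $v,v'\in V$,
equations \eqref{TW} and \eqref{TV} become
\begin{equation}\label{main}
T_v\in\rho([v,\psi]\otimes f)+\mf a,\qquad
T_vv'+T_{v'}v=f([v,v'])\psi .
\end{equation}

Let $w_1,\dots,w_m$ be a basis of $W$, with dual basis $e_1,\dots,e_m$. Let
$a_+$ and $a_-$ be highest and lowest weight vectors of $V'$. Acting by $SL(W)$
on the data of Lemma~\ref{lRank}, we may take $f=e_m$. The vectors $\psi$ that
occur with this $f$, together with 0, form a space stable under the upper
triangular matrices. So we may take $\psi=a_+\otimes b_0$ with $b_0\neq0$.

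\subsection{The module $V'$}
Let $(\lambda_1,\dots,\lambda_m)$ be the highest weight of $\rho$. Since
$[V,V]=W$, the module $V'$ occurs in $(V')^*\otimes W$. By Pieri's rule, it
occurs once, and there is an $i$ such that
\[
\lambda_j+\lambda_{m+1-j}=\delta_{ij}\quad\text{for all }j.
\]
By symmetry, $i=l+1$ and $\lambda_{l+1}=\frac12$. Multiplicity one gives
\[
[a\otimes b,\,a'\otimes b']=(b,b')\,\beta(a,a'),
\]
where $\beta\colon V'\otimes V'\to W$ is equivariant, and $(\cdot,\cdot)$ is a
non-degenerate invariant form on $V''$.

Take $v=a_-\otimes b$ with $(b,b_0)\neq0$. The weight of $[v,v]$ has the two
non-zero coordinates $2\lambda_{l+1}$ and $2\lambda_1$, so $[v,v]=0$. The
vector $a_-\otimes a_+$ generates $V'\otimes V'$, so $[v,\psi]\neq0$. By
weight, $[v,\psi]$ is a multiple of $w_{l+1}$.

Now \eqref{main} with $v'=v$ gives $\rho(E_{l+1,m})a_-\in\C a_-$. Hence
$\rho(E_{l+1,m})a_-=0$, that is, $\lambda_1=\lambda_{l+1}$. So the first $l+1$
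coordinates of $\lambda$ equal $\frac12$, and the others equal $-\frac12$.
Therefore, as an $\mf{sl}(W)$-module,
\[
V'=\Lambda^lW^*,\qquad a_+=e_K\ \text{ for }K=\{l+2,\dots,m\},
\]
and $\beta$ is the exterior product with values in $\Lambda^{2l}W^*\simeq W$.

\subsection{The number $l$ and the module $V''$}
Split $\{1,\dots,2l\}$ into two $l$-element sets $R$ and $S$. Apply
\eqref{main} to $v=e_R\otimes b$ and $v'=e_S\otimes b'$, and take the component
in $e_K\otimes V''$. The terms from $\mf a$ do not contribute, since $m\in K$.
We get
\[
(b,b')\,b_0\in\C b'+\C b .
\]
Moreover, the summand $\C b'$ is absent if $R\cap K\neq\emptyset$, because then
$[v,\psi]=0$. Similarly, the summand $\C b$ is absent if
$S\cap K\neq\emptyset$.

\underline{$l\geq3$}. We can choose both $R$ and $S$ to meet $K$. Then the form
on $V''$ vanishes, which is impossible.

\underline{$l=2$}. For $R=\{1,2\}$ and $S=\{3,4\}$, we get $(b,b')b_0\in\C b'$
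for all $b,b'$. So $\dim V''=1$ and $\mf a=0$.

\underline{$l=1$}. Since $\beta$ is skew-symmetric, so is the form on $V''$.
The vector $b_0$ lies in every non-degenerate plane. So $\dim V''=2$ and
$\mf a=\mf{sl}(2)$.

\subsection{The component $\fg_{-3}$}
It is a quotient of $W\otimes V$. By \eqref{onto}, it equals $[X,V]$ for every
non-zero $X\in W$.

For $l=1$, the irreducible summands of $W\otimes V$ have dimensions 2 and 16,
and $\dim V=6$. So $\fg_{-3}$ is $0$ or $V''$.

For $l=2$, they have dimensions 5 and 45, and $\dim V=10$. The first summand is
excluded as well, since the contraction $\iota_X\colon\Lambda^2W^*\to W^*$ is
not onto. So $\fg_{-3}=0$.

In each case the brackets are unique up to scaling. Thus $\fg_-=\mf e_-$ and
$[\fg_0,\fg_0]=[\mf e_0,\mf e_0]$ for one of the three algebras $\mf e$ of
(F3).

\subsection{The positive part}
The space $\fg_-\oplus[V,\fg_1]\oplus\fg_{>0}$ is an ideal, so
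$\fg_0=[V,\fg_1]$.

\underline{$l=1$}. Here $\fg\subset\mf e$. The element $y$ acts on $W$ as
$\pm e_3\otimes e_3\otimes b_0$, so $\fg_1$ contains the summand
$S^2W^*\otimes\C^2$. The tensor product of this summand with $V$ has no
$\mf{sl}(W)$-invariants, while $[V,\fg_1]\supset\mf a$. So $\fg_1$ contains the
other summand too. By (F3), $\fg=\mf e$.

\underline{$l=2$}. An element of $\fg_1$ that commutes with $W$ is zero, since
its brackets with $V$ act trivially on $W$. So
$\fg_1\subset W^*\otimes\Lambda^2W^*$.

Suppose that $\fg_1$ contains the summand $\Lambda^3W^*\simeq V^*$. Take
$y'\in\fg_1$ with $[X,y']=\iota_Xe_{345}$, and take $v=e_{12}$. Up to a
non-zero factor, $[v,y']$ acts on $W$ as $\diag(0,0,1,1,1)$, and therefore
multiplies $v$ by $\frac32$. This contradicts $2[v,[v,y']]=[[v,v],y']=0$.

So $V^*$ does not occur in $\fg_1$, and $\fg_0=[V,\fg_1]=\mf{sl}(5)$. Hence
$\fg\subset\mf e$. Since $\fg_1\neq0$, (F3) gives $\fg=\mf e$.

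The algebras obtained in Steps 4 and 5 differ in the dimensions of their
components. This completes the proof of Theorem~\ref{thC}. \qed

\section{On earlier work}\label{history}

\textbf{The classifications.} The exceptional algebras are due to
Shchepochkina \cite{Sh}; the algebra $\mf{kas}$ was found independently by
Cheng and Kac. The classification of simple linearly compact Lie superalgebras
is stated in \cite{K4} and relies on \cite{CK1, CK2}. Cantarini and Kac
\cite{CaKa} determined the W-gradings and the maximal open subalgebras of the
algebras on that list. The list of \cite{LSh} is used again in \cite{LSh2}.

\textbf{The missing series.} In Step 4 of \cite{LSh}, the case
$\fg_{-1}=\Pi(\Lambda(n))$ is reduced to subalgebras $\fg_0$ that are
homogeneous in the $\xi_i$. The component $\fg_0$ of $\tb(n;n)$ is not of this
kind: its vector fields form $\widetilde{\mf{svect}}(0|n)$. In Kac's scheme,
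our algebras are deformations of $SKO(n,n+1;1)$, for which \cite{CK1} reports
no non-trivial filtered deformation. We have not located the faulty step there.

Twisting by $1+\xi_1\cdots\xi_n$ is an old device. It gives
$\widetilde{\mf{svect}}(0|n)$ in \cite{K1}, and the deformations of Kotchetkov
and of Cheng and Kac, see \cite{CK1, K5}. The description of
$\mf b_\lambda(2)$ by densities rests on Grozman's invariant operators, see
\cite{LSh}. We know of no earlier appearance of $\mf p(J)$ or $\tb(n;n)$.

\textbf{Exponentiable elements.} The existence of a maximal open subalgebra
containing $\cE$ is the main new idea of \cite{K4}. It is proved there by
Guillemin's method of characteristic varieties \cite{Gu}, and Kac remarks in
\cite[\S3]{K5} that he could not simplify that argument. The use of stabilizers
in Lemma~\ref{lOpen} goes back to Guillemin. The PBW argument is the one known
from the Kac--Fernando lemma on locally finite elements \cite{K2, F}. Our
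contribution is to combine the two. The proof of Lemma~\ref{lSplit} is the
usual Poincar\'e--Dulac normalization.

\textbf{Compatible gradings.} In \cite{LSh}, Theorem~\ref{thC} is quoted from
\cite{K4}, where this case is treated by the growth method. Steps 3--5 use
neither growth estimates nor the classification of finite-dimensional simple
Lie superalgebras.

The search for elements of rank 1 comes from \cite{GQS}, and is the method of
\cite{LSh} for incompatible gradings. Testing the Jacobi identity on extreme
weight vectors follows \cite{K1}. Clifford algebras were used for a purpose
similar to that of Step 4 in the theory of superconformal algebras
\cite{K3, Y}.

\subsection{Dictionary of notation}\label{notation}
Up to completion and regrading, the names used above correspond as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|l|l||l|l|}
\hline
\text{here}&\text{Kac}&\text{here}&\text{Kac}\\ \hline
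\mf{vect}&W&\mf{le},\ \mf{sle}'&HO,\ SHO\\
\mf{svect},\ \mf{svect}'&S&\widetilde{\mf{sb}}_\mu&SHO^\sim\\
\mf h,\ \mf k,\ \mf m&H,\ K,\ KO&\mf{vas},\ \mf{kas}&E(4,4),\ E(1,6)\\
\mf b_\lambda,\ \mf b'_1,\ \mf{sm}&SKO(n,n+1;\beta)&
 \mf{vle},\ \mf{mb}&E(3,6),\ E(3,8)\\
\mf b'_\infty&SKO(n,n+1;1)&\mf{kle}&E(5,10)\\ \hline
\end{array}
\]

\end{document}
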